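\documentclass[11pt,reqno]{amsart}
\usepackage{a4,amsmath,amssymb}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{consequence}{Consequence}
\numberwithin{equation}{section}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

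\begin{document}

\title[Infinitely many spectral gaps on all coverings]
{Infinitely many spectral gaps on all coverings of an arbitrary closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed manifold of dimension $d\ge2$ carries a smooth
metric for which a sequence of intervals tending to infinity avoids the
Laplace spectrum of every covering. There is no condition on the manifold or
on the covering group, and such metrics are dense in the $C^\alpha$-topology
for each $\alpha<1$. The proof combines Rokhlin towers for the geodesic flow
with the resonances of a thin round tube.
\end{abstract}
\maketitle

\section{Introduction}

The Laplacian on a non-compact covering $X\to M$ of a closed Riemannian
manifold is a geometric relative of the periodic Schr\"odinger operator. A
\emph{gap} is a bounded component of the complement of its spectrum. Lled\'o
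and Post \cite{LP} showed that, for a residually finite covering group and any
$n$, some periodic metric has at least $n$ gaps. Schoen and Tran \cite{ST}
extended this to all coverings. In both works the metric depends on $n$ and
degenerates as $n\to\infty$. Here we obtain infinitely many gaps with one
smooth metric, close to any given one.

\subsection{Statement of the main result}

For an orthogonal or unitary representation $\rho$ of $\pi_1(M)$, of any
dimension, let $\Delta_g^\rho\ge0$ be the Laplacian on $\rho$-equivariant
functions on the universal covering $\widetilde M$. Permutation
representations give the Laplacians of all coverings, normal or not.

\begin{maintheorem}
Let $(M,g_0)$ be a closed connected Riemannian manifold of dimension $d\ge2$.
There is $C_0$ such that for every $\eps>0$ there exist a $C^\infty$ metric
$g$ with
\[
 \|g-g_0\|_{C^0}<\eps,\qquad \|g-g_0\|_{C^1}\le C_0,
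\]
and non-empty open intervals $J_1,J_2,\dots$ tending to infinity, such that
\[
 J_n\cap\spec\Delta_g^\rho=\emptyset\qquad\text{for all $n$ and all $\rho$.}
\]
In particular, on every non-compact covering of $(M,g)$ both the spectrum and
the essential spectrum have infinitely many gaps.
\end{maintheorem}

\subsection{Motivation and related work}

By the Bethe--Sommerfeld conjecture, proved by Parnovski \cite{Pa}, a
Schr\"odinger operator on $\R^d$, $d\ge2$, with smooth periodic potential has
finitely many gaps. The analogous question for coverings is raised in
\cite{LP0} and \cite{ST}. Finitely many gaps on abelian coverings were
produced by Post \cite{Po}, and placed near given intervals by Khrabustovskyi
\cite{Kh}. Lott \cite{Lo} found a non-periodic surface of finite area with
infinitely many gaps. Recently Ammari, Gao and Qiu \cite{AGQ} obtained
infinitely many gaps for periodic divergence-form operators on $\R^2$ with
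bounded measurable coefficients. Like them, we add one gap at a time. Their
insertions have a fixed contrast, whereas ours must be small with all
derivatives.

\begin{consequence}[No covering forces finiteness]
Every non-compact covering of a closed manifold of dimension $d\ge2$ has a
smooth periodic metric for which the Bethe--Sommerfeld property fails. On
$\R^d$, and on hyperbolic space with a torsion-free cocompact lattice, it can
be taken $(1+\eps)$-bi-Lipschitz to the standard metric.
\end{consequence}

\begin{consequence}[Density]
By interpolation, the smooth metrics of the Main Theorem are dense among
smooth metrics in the $C^\alpha$-norm, for each $\alpha<1$. By
Lemma~\ref{lem:stable}, the existence of the intervals $J_n$ is then generic
in the $C^\alpha$-closure of the smooth metrics.
\end{consequence}

Several ideas below have known origins. That identical resonators open gaps is
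the decoration mechanism of Schenker and Aizenman \cite{SA}. Round spheres
serve as building blocks in \cite{ST}, and bounds uniform in $\rho$ are
central in \cite{LP}. Bordered operators (Grushin problems) and the flux form
are used as in \cite{SZ}. Effective potentials are built from many small
scatterers in \cite{Ra}.

\subsection{An outline of the argument}

We first immerse in $M$ a thin neighbourhood of a great circle of a round
sphere, in such a way that it meets every geodesic. At suitable frequencies
$1/h$ this tube carries $ch^{1-d}$ quasimodes with exponentially small error,
the \emph{resonators}. A very weak coupling to them acts like a strong
perturbation of the same rank.

The constant $c$ is too small to wall off a fundamental domain. It suffices,
however, to cut each geodesic at rare times, which Rokhlin towers allow at
arbitrarily small cost. What is left has rank $o(h^{1-d})$. Finally, the
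required couplings are produced by tiny potentials, and these by a conformal
factor. The construction leaves a smaller round region intact and can
therefore be repeated.

\subsection*{Organisation of the paper}

Section~\ref{sec:pre} collects tools. Sections~\ref{sec:geo}
and~\ref{sec:ports} contain the geometry. Section~\ref{sec:border} opens a gap
for a bordered operator, and Sections~\ref{sec:wire} and~\ref{sec:pot} realise
this operator by a potential. The proof is completed in
Section~\ref{sec:proof}.

\section{Preliminaries: equivariant Laplacians and beams}\label{sec:pre}

We work over $\R$, since unitary representations are also orthogonal. Let
$\sigma(g)$ be the closure of $\bigcup_\rho\spec\Delta_g^\rho$.

\begin{lemma}\label{lem:stable}
A compact interval disjoint from $\sigma(g)$ is disjoint from $\sigma(g')$ for
all $g'$ sufficiently $C^0$-close to $g$.
\end{lemma}
\begin{proof}
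For $\lambda$ in the interval, the form $\int(|du|^2-\lambda|u|^2)$ defines an
isomorphism $H^1\to H^{-1}$, uniformly in $\lambda$ and $\rho$. The change of
metric is a uniformly small perturbation of it.
\end{proof}

\subsection{Conventions}

Let $h\to0$ and $P=h^2\Delta-1$. A quantity is \emph{tame} if it is
$O(h^{-C})$ for some $C$, \emph{negligible} if it is $O(h^\infty)$, and
\emph{exponentially small} if it is $O(e^{-c/h})$. We write $A\lesssim B$ for
$A\le h^{-C}B$. The word \emph{few} means $O(h^{1-d+1/200})$ many. We use the
scales
\[
 r_1=h^\delta,\quad \delta=\frac1{1200d},\qquad r_2=h^{1/100},\qquad
 r_3=h^{1/20}.
\]
Functions are measured in $H^1$ and sources in $H^{-1}$. Until the end of
Section~\ref{sec:wire}, identities and estimates hold up to negligible errors
unless more is claimed. Microlocalisation refers to the symbol classes
$S_\vartheta$, $\vartheta<1/2$, for which we use the standard calculus and
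Egorov's theorem \cite{Zw}.

All auxiliary objects are \emph{local}: they are built from scalar functions
on $\widetilde M$ supported in a compact set independent of $h$. Such a
function $b$ stands for the family of its translates. For a representation
$\rho$ on $\mathcal H$ it defines the map
\[
 \mathcal H\ni c\longmapsto\sum_\gamma b(\gamma^{-1}\cdot)\rho_\gamma c,
\]
with adjoint $u\mapsto\ip ub\in\mathcal H$. Local spaces and operators are
treated likewise, and dimensions are counted modulo translation. Each support
meets boundedly many of its translates. Hence local identities and norm bounds
for scalar functions hold uniformly for all $\rho$, and we suppress $\rho$ and
$\mathcal H$.

\subsection{Counting states}

On $T^*\R^{d-1}$ we use Gaussian coherent states. On the space of oriented
great circles $c$ of $\Sp^d$, with $h^{-2}=l(l+d-1)$, we use the normalised
spherical harmonics $Y_c$ obtained by rotating $(x_1+ix_2)^l$. Both families
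resolve the identity, and their overlaps are at most $\exp(-c\dist^2/h)$. For
a bounded set $\Omega$ of parameters, let $T_\Omega$ be the part of this
resolution over $\Omega$, and let $E(\Omega)$ be its spectral subspace for
$[\frac12,1]$.

\begin{lemma}\label{lem:count}
The elements of $E(\Omega)$ are tame superpositions of coherent states from
$\Omega$. The space contains all functions microlocalised in $\Omega$ at
distance $\ge h^{1/3}$ from $\partial\Omega$. For coherent states at a fixed
distance from $\partial\Omega$ the error is exponentially small. Moreover
\[
 \dim E(\Omega)=(2\pi h)^{1-d}\bigl(\vol\Omega\,(1+O(h))
 +O(\vol\{\dist(\cdot,\partial\Omega)<h^{1/3}\})\bigr).
\]
\end{lemma}
\begin{proof}
We have $T_\Omega^{-1}\le2$ on $E(\Omega)$, the projection onto
$E(\Omega)^\perp$ is at most $2(1-T_\Omega)$, and
$|\dim E(\Omega)-\tr T_\Omega|\le2\tr(T_\Omega-T_\Omega^2)$. Now use the decay
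of the overlaps.
\end{proof}

\subsection{Beams and transport}

Near a point of $S^*M$, a Fourier integral operator $F$ conjugates $P$ to
$hD_t$ on $\R_t\times\R_y^{d-1}$ \cite[Proposition~3.5]{SZ}. Its polar part
does the same, so we may take $F$ microlocally unitary. The propagator
continues this normal form along orbits.

A complex function $a(y)$ thus gives a microlocal solution. Its suitably
normalised real part $z(a)$ is called a \emph{beam}. It is carried by a family
of orbits and their reverses. Let $\theta(t)$ be a smooth step from $0$ to $1$
of length $r_3$. Let $w(a)$ correspond in the same way to $\theta(t)a(y)$, and
let $s(a)=Pw(a)$ be the \emph{source} at the step. The model gives
\begin{equation}\label{eq:flux}
 \ip{z(a)}{s(a')}=\omega(a,a'),\qquad
 \ip{w(a)}{s(a')}=\tfrac12\omega(a,a'),\qquad
 \omega=\operatorname{Im}\ip\cdot\cdot .
\end{equation}
The form $\omega$ is preserved along the flow.

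We shall often \emph{transport} a local source $b$, that is, write $b=Pz+b'$
with $z,b'$ local, tame and linear in $b$. Ellipticity removes the part of $b$
off $S^*M$. Integration in $t$ moves the rest along the flow for any bounded
time. Near a transversal section, $b'$ can be taken of the form $s(a)$.

\section{Construction of the background metric}\label{sec:geo}

Let $U\subset\Sp^d$ be a tube around a great circle. If $d\ge3$, a
\emph{sheet} is a hypersurface at constant distance from this circle. It is a
quadric ruled by great circles. If $d=2$, the only sheet is the circle itself.
In both cases the circles in a sheet form a compact submanifold of codimension
at least $2$ in the space of great circles. We identify sets of geodesics with
invariant subsets of $S^*M$, and write $\cC(x)$ for the fibre of such a set
$\cC$ over $x$.

\begin{proposition}\label{prop:geo}
There are smooth metrics $g_*$, arbitrarily $C^0$-close to $g_0$ and bounded
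in $C^1$, with the following property. After multiplying $g_*$ by a constant,
there are a null-homotopic isometric immersion $\iota\colon U\to M$ and
finitely many sheets, with image $\Sigma$ and set of rulings $\cC_0$, such
that:
\begin{itemize}
\item[(G1)] $\iota$ is injective on the unit tangents of the great circles in
$U$, and some segment of the tube is covered only once.
\item[(G2)] The preimage of $\Sigma$ in $\widetilde M$ is connected.
\item[(G3)] Every geodesic not in $\cC_0$ crosses a sheet transversally at a
point $x$ where its direction $\xi$, and the direction $e$ of a ruling of this
sheet, satisfy
\[
 \xi\pm e\notin\cC_0(x)+\cC_0(x).
\]
\end{itemize}
\end{proposition}

\begin{proof}
Call a constant \emph{uniform} if it depends only on $g_0$ and a fixed finite
atlas. Steps 2--4 give a uniform $C^1$-bound for $g_*$, whatever is chosen in
Step 1. So the $g_0$-curvature of the $g_*$-geodesics has a uniform bound
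$\kappa_0$, which we may use from the start.

\emph{Step 1: spindles.} In coordinates $(x^1,t,y)$, $y\in\R^{d-2}$, a
\emph{spindle} is a set
\[
 \{x^1=\mathrm{const},\ t\in I,\ |y-y_0|\le a(t)\},
\]
where $a\ge0$ is a bump supported inside the compact interval $I$, and
$\|a\|_{C^2}\le1$. We claim that there are finitely many disjoint spindles
such that each complete curve of curvature at most $\kappa_0$ crosses one of
them transversally in its interior.

The $C^{1,1}$ arcs of curvature at most $\kappa_0$ and of a fixed small length
form finitely many $C^1$-compact families, on each of which one coordinate
$x^1$ has non-vanishing derivative. Treat the families in turn, using spindles
much shorter than the arcs. Being connected, an arc has an interior point
outside the spindles of the earlier families. Place a small spindle there. It
also serves for all nearby arcs, so finitely many suffice for the family.
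Slightly changing their levels makes them disjoint.

\emph{Step 2: a ribbon.} Join the axes of the spindles into a contractible
closed curve $\gamma$ of length at least $20$ and uniformly bounded curvature.
By general position we may assume that the union of $\gamma$ and the spindles
has only finitely many self-intersections, at which $\gamma$ crosses the
interior of a spindle (or itself, if $d=2$) transversally. By adding detours,
arrange that a lift of $\gamma$ crosses a spindle of its translate by each of
a finite set of generators of $\pi_1(M)$.

Thicken $\gamma$ to an immersion $F(t,y,z)$, with $|y|<1$ and $z\in\R$ small.
Along a spindle take $F=(\mathrm{const}+z,\,t,\,y_0+(a(t)+a_0)y)$. Elsewhere
use a normal frame and the width $a_0$. In a ball of small radius $R_0$ about
each crossing, replace the \emph{fibres} $F(\cdot,y,z)$ by their tangent lines
in normal coordinates, and interpolate on the scale $R_0$. This change is
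$C^1$-small and multiplies the curvature bound by a uniform factor. If the
ribbon is thin enough, all double points of $F$ lie well inside these balls.

For $0\le K\le1$ let $g^K$ be obtained from $g_0$ by inserting in each ball
the gnomonic model of curvature $K$, again interpolating on the scale $R_0$.
Then $\|g^K-g_0\|_{C^1}=O(R_0)$, and the fibres are geodesics in the balls.

\emph{Step 3: one long curve.} If $d=2$, let $c$ be the central fibre. Let
$d\ge3$. For every $Q$ there is a finite union $A$ of layers
$(y_i+Q\Z^{d-2})\times\{iQ\}$ which comes within $1/Q$ of every line with
$|dy/dz|\le Q$. Indeed, these lines form a compact set modulo $Q\Z^{d-2}$. By
averaging over $y_i$, each new layer comes within $1/(2Q)$ of a fixed
proportion of the lines not yet approached. The measure left after $n$ layers
thus decays exponentially. But a line staying $1/Q$ away would be surrounded
by a set of measure $\ge cn^{2-d}$ of lines staying $1/(2Q)$ away.

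Take $Q$ large in terms of $F$, then $w$ small, and keep the fibres with
$(y,z)\in wA$ in a slightly narrower ribbon. Except at the crossings they are
$20w$ apart. Every curve of curvature at most $\kappa_0$ passes within $w/2$
of one of them, at an angle bounded below independently of $w$.

Join the chosen points of $wA$ by a tree with bounded degree and edges of
length $O(w)$. Along an arc of $\gamma$ free of spindles and crossings,
exchange the two ends of each edge. This can be done in boundedly many rounds
of well separated exchanges. As $d-1\ge2$, the points can be kept $Qw/10$
apart. The displacements are $O(w)$ with all $t$-derivatives. The product of
the transpositions of a tree is a full cycle, so the fibres now form one
contractible closed curve $c$ of uniformly bounded curvature.

\emph{Step 4: the round tube.} By continuity, choose $K\in(0,1)$ such that $c$
has $g^K$-length $2\pi/\sqrt K$. Take a periodic orthonormal normal frame
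which is parallel in the crossing balls and rotates at a uniformly bounded
rate elsewhere. Fermi coordinates identify the $5w$-tube about $c$ with a tube
in the sphere of curvature $K$. The two metrics differ by $O(w)$, and the
gradient of the difference is uniformly bounded for small $w$. They coincide
where the tube overlaps itself. Interpolating between the radii $4w$ and $5w$
defines $g_*$. Let $U$ have radius $4w$ and, if $d\ge3$, take the sheets of
radii $w$ and $2w$.

\emph{Step 5: verification.} Overlapping branches of the tube are transversal,
which gives (G1). At each crossing a strand of one branch passes within $w/2$
of a strand of the other. The sheets of the first strand then meet those of
the second. With the detours of Step 2 this gives (G2).

Let $d\ge3$. A geodesic crosses the sheets of some strand, of direction $e_1$,
transversally at four points of an arc of length $O(w)$. At such a point,
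$\cC_0(x)$ is within $O(w)$ of $\{\pm e_1\}$, or of $\{\pm e_1,\pm e_2\}$ if
$x$ also lies on a sheet of a second branch. A sum of three of these vectors
is a unit vector only if it is one of them. So (G3) can fail only if $x$ lies
on a second sheet and $\xi=\pm e_2+O(w)$. In that case the arc moves only by
$O(w^2)$ across the second branch, and meets just one of its sheets. A great
circle not contained in this quadric meets it at most twice along the arc.
Hence one of the four points satisfies (G3). If $d=2$, failure means
$\xi=\pm e_2$, so that the geodesic is $c$.
\end{proof}

From now on the tube has curvature $1$ and $h^{-2}=l(l+d-1)$ with
$l\to\infty$. Let $\cG$ be the class of smooth metrics which equal $g_*$ near
$\Sigma$ and satisfy (G3). It is stable under $C^2$-small changes vanishing on
a fixed neighbourhood of $\Sigma$: geodesics near $\cC_0$ are unaffected, and
on the remaining compact set (G3) is an open condition. The Main Theorem will
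follow by iterating the next result.

\begin{theorem}\label{thm:step}
For $g\in\cG$, $m\in\mathbb N$ and $\lambda_0>0$ there are $g'\in\cG$,
arbitrarily $C^m$-close to $g$, with
$(\lambda_0,\infty)\not\subset\sigma(g')$.
\end{theorem}

\section{Resonators, ports and sections}\label{sec:ports}

Fix $g\in\cG$. The sets chosen in this section do not depend on $h$, and all
sets of circles contain both orientations.

A geodesic not in $\cC_0$ meets $\Sigma$ at isolated times. So if
$R=\{\dist(\cdot,\Sigma)<\varrho\}$ is thin enough, then $g=g_*$ on
$\overline R$, and all geodesics in $\overline R$ are great circles of $U$
close to $\cC_0$. For all but countably many $\varrho$, those which touch
$\partial R$ form a null set. Fix such a $\varrho$.

\begin{lemma}\label{lem:generic}
After a $C^\infty$-small change of $g$ vanishing on $\overline R$, the closed
geodesics which leave $\overline R$ form a null set.
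\end{lemma}
\begin{proof}
Consider $e^{2\phi}g$, where $\phi$ ranges over a Hilbert space of smooth
functions vanishing on $\overline R$ which contains a dense subset of
$C_c^\infty(M\setminus\overline R)$. Give it a non-degenerate Gaussian measure
and fix an initial direction. Suppose that for $\phi_0$ its geodesic leaves
$\overline R$ and has least period $T$. A variation concentrated near a simple
point outside $\overline R$, with non-zero normal derivative, displaces the
return to first order. So the nearby $\phi$ for which the geodesic closes at a
time near $T$ lie in a $C^1$ hypersurface. Countably many such hypersurfaces
cover all cases, and they have measure zero. Apply Fubini's theorem.
\end{proof}

\subsection{Ports}

Choose an open neighbourhood $\cC_2$ of $\cC_0$ whose closure consists of
circles in $R$. By compactness there is a neighbourhood $\cC_1\Subset\cC_2$ of
$\cC_0$ such that, for geodesics outside $\cC_2$, (G3) holds with a uniform
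margin and with $\cC_1(x)$ in place of $\cC_0(x)$.

Let $0\le V\le1$ be smooth, zero near $\Sigma$, and equal to $1$ outside a very
small neighbourhood of $\Sigma$ in $R$. By (G1) and compactness we may assume
that every circle in $\overline R$ outside the interior of $\cC_1$ meets the
interior of $\{V=1\}$ in the singly covered segment of the tube. Put
\[
 \cO=\operatorname{int}\{V=0\}\setminus\Sigma.
\]
Let $\cU\Subset\cC_1$ be a tubular neighbourhood of $\cC_0$ whose closure
consists of circles in $\operatorname{int}\{V=0\}$.

Move the points in (G3) slightly off $\Sigma$, along the geodesic. By
compactness we get finitely many \emph{ports}. Each consists of a ball
$O\Subset\cO$ with analytic coordinates, an open set of covectors $\xi$ over
$O$, and an open set of circles, relatively compact in $\cU\setminus\cC_0$,
which cover $\overline O$ with covectors $e$. They satisfy
\begin{equation}\label{eq:protect}
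 |\xi\pm e+e'+e''|\ge c>0\qquad
 \text{for all covectors $e',e''$ of $\cC_1$ over $O$.}
\end{equation}
In particular $\xi$ stays away from $\cC_1$. In each port fix two close
parallel hypersurfaces transversal to the $\xi$ and the $e$. We arrange that
each geodesic outside $\cC_2$ crosses both hypersurfaces of some port, with a
covector $\xi$ of that port.

\subsection{A small section}

Let $\eps_0>0$ be small. It will be fixed in Section~\ref{sec:wire}, in terms
of the ports alone.

\begin{lemma}\label{lem:section}
There are a smooth relatively compact domain $\cZ\supset\overline{\cC_2}$ of
circles in $R$, and a set $B$ of port covectors over the port hypersurfaces,
with the following properties. The set $B$ has piecewise smooth boundary and
is disjoint from $\cZ$. Every orbit outside $\cZ$ meets $\overline B$ within
bounded time. The fibres of $B$ have measure $O(\eps_0)$.
\end{lemma}
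\begin{proof}
Parametrise the geodesics through a port by their intersections $(y_1,y_2)$
with its two hypersurfaces. By Lemma~\ref{lem:generic}, the periodic ones
outside $\cZ$ have arbitrarily small measure if $\cZ$ is large enough. To the
non-periodic ones we apply the marker lemma \cite[Lemma~6.7]{KM}: a countable
Borel equivalence relation with infinite classes has a decreasing sequence of
Borel sets, each meeting all classes, with empty intersection.

Hence an open set $Y$ of measure less than $\eps_0^2$ meets all orbits outside
$\cZ$. By compactness we may take $Y$ to be a finite union of cubes, and the
hitting times are bounded. The $y_1$ whose fibre in $Y$ has measure greater
than $\eps_0$ form a set of measure at most $\eps_0$. Place this part of $Y$ on
the second hypersurface and the rest on the first. Finally remove $\cZ$.
\end{proof}

\subsection{The resonators}

Let $\cF$ be the real part of $E(\cZ)$. We multiply its elements by a Gevrey
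cut-off in $U$, equal to $1$ near the circles of $\overline\cZ$, and push them
forward by a lift of $\iota$. By (G1) this map is isometric and its translates
are orthogonal. For $f\in\cF$, the source $Pf$ is exponentially small.

\begin{lemma}\label{lem:inout}
Up to exponentially small errors, each $f\in\cF$ splits linearly in $\cF$ as
$f^\inn+f^\out$, where $f^\inn$ is a tame superposition of the $Y_c$ with
$c\in\cC_1$, and
\[
 \|f^\out\|\lesssim\|V^{1/2}f\|_{L^2}+e^{-c/h}\|f\|.
\]
\end{lemma}
\begin{proof}
Take $f^\inn=T_{\cC_1}f$. We must bound $\ip f{Y_c}$ for $c\notin\cC_1$. This
is exponentially small unless $c$ is close to $\cZ$. On the sphere, let
$\theta$ be a unit step in the angle along $c$. By Green's formula,
$\ip f{[P,\theta]Y_c}$ does not depend on the position of the step. Averaging
over the position shows that it is $\ip f{Y_c}$ times a constant of order $h$,
since $Y_c$ is the only harmonic of degree $l$ with its angular momentum.
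Place the step where $V=1$ and the tube is singly covered.
\end{proof}

\section{A spectral gap for a bordered operator}\label{sec:border}

A \emph{bordered form} is a tame local quadratic form
\begin{equation}\label{eq:border}
 \cA(u,c)=\ip{Pu}u+2\sum_ic_i\ip{b_i}u+S(c,c)
\end{equation}
in $u\in H^1$ and finitely many variables $c_i$. We call it \emph{regular} if
it has a tame inverse on $\{u\perp\cF\}$ and annihilates the vectors $(f,Lf)$,
$f\in\cF$, for some tame local map $L$.

\begin{proposition}\label{prop:border}
There is a regular bordered form with $L=0$ and sources of two kinds. Those of
the first kind are microlocalised within $O(r_3)$ of a pair $\pm v$ with
$v\in B$. Only $O(\eps_0r_1^{d-1}h^{1-d})$ of them lie over any ball of radius
$r_1$, and their variables do not occur in $S$. The sources of the second kind
are few.
\end{proposition}

\subsection{Towers and mirrors}

Add to $B$ its reverse and all covectors of $\cZ$ over one cross-section of the
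tube. Cut the resulting section into small \emph{pieces}, on each of which the
normal form holds. Triangulate $M$ by small simplices, called \emph{cells}. We
may assume that their \emph{faces} of codimension one and the hypersurfaces
carrying the pieces are in general position.

The \emph{singular set} in $S^*M$ consists of the boundaries of the pieces,
the covectors tangent to faces, and the covectors over the $(d-2)$-skeleton or
over an intersection of two of the above hypersurfaces. It has codimension $2$.
Call a point of the section \emph{good} if its orbit stays $r_2$ away from the
singular set during a fixed time interval $[-T,T]$, where $T$ exceeds all
return times. The other points have measure $O(r_2)$.

Tile the pieces by cubes of side $r_3$, keep those containing a good point,
and shrink them by $r_3^2$. The flow-out of such a cube up to its first return
is a \emph{tower}. No orbit segment is its own reverse. So, for small pieces,
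a segment and its reverse start in different pieces. Number the pieces, and
keep a tower only if it starts in a lower piece than its reverse. The kept
towers and their reverses are $cr_3^2$-separated, except where their ends meet
the section.

These towers and their reverses fill each piece, on arrival and on departure,
up to measure $O(r_2)$. They fill the flux through each face up to
$O(r_2^{1/2})$. Indeed, crossings at an angle below $r_2^{1/2}$ have flux
$O(r_2)$, and an orbit segment has $O(r_2^{-1/2})$ other crossings.

A tower $T$ carries the beams $z(a)$ with $a\in E_T:=E(\text{its cube})$.
Towers in $\cZ$ are \emph{closed}. Their beams close up, because
$\exp(2\pi i\sqrt{\Delta+(d-1)^2/4})$ is scalar on the sphere, and they belong
to $\cF$ by Lemma~\ref{lem:count}. The other towers are \emph{open}, and their
beams and sources are orthogonal to $\cF$.

On each tower place steps, called \emph{stations}, at time $cr_2$ before and
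after each crossing of a face. On an open tower add two \emph{end stations},
at times between $r_3$ and $2r_3$ from its ends. All stations are at distance
$\ge cr_2^2$ from the faces. Fix an orthonormal basis of $E_T$, and for each
station $j$ of $T$ put
\[
 L_j=e^{i\vartheta_j}\R^{\dim E_T}\subset E_T.
\]
This space is Lagrangian for $\omega$. The sources $s_j(a)$, $a\in L_j$, form
the \emph{mirror} at $j$.

For a station next to a face and $a\in L_j$, take the part of the beam $z(a)$
on the side of the face, that is, $w_j(a)$ or $z(a)-w_j(a)$, and cut it off
sharply at the face. We call it a \emph{standing wave}. By \eqref{eq:flux} it
is orthogonal to all mirrors.

\begin{lemma}\label{lem:phase}
The phases $\vartheta_j$ can be chosen so that:
\begin{enumerate}
\item[(i)] two phases on one tower differ by at least $h^C$ modulo $\pi$;
\item[(ii)] at each piece $|a|+|a'|\lesssim|a+a'|$, where $a$ and $a'$ lie in
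the sums of the $L_j$ of the arriving and the departing end stations;
\item[(iii)] a sum of standing waves on one side of a face is tamely bounded
by the $L^2$-norm of its trace.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the phases independently and uniformly. Then (i) holds with probability
near $1$. For (ii), add a parameter $\vartheta$ to all departing phases. For
(iii), add $\pm\vartheta$ to the phases concerned, according to the direction
of crossing. Call $\vartheta$ bad if the inequality fails with constant
$h^{-3C}$, and let $a_\vartheta$ be the real unit coefficient vector of the
rotated part of a witness.

For two bad values we have
\[
 |\sin(\vartheta-\vartheta')\ip{a_\vartheta}{a_{\vartheta'}}|\le h^{3C-C'},
\]
with $C'$ independent of $C$. In (ii) this holds because $\omega$ vanishes on
the arriving sum. In (iii) it follows from Green's formula in the cell and
\eqref{eq:flux}. Thus $h^C$-separated bad values give almost orthonormal
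vectors, and there are $O(h^{1-d})$ of them. So the bad values have measure
$O(h^{C+1-d})$, which is small for large $C$.
\end{proof}

\subsection{Two estimates}

Let $\Pi$ be the $L^2$-projection onto the span of the end mirrors. Put
\[
 H_b=\{u\in H^1: \Pi u=0,\ u\perp\cF\}.
\]
Below, $\ell$ denotes a tame local family of few functionals, which we enlarge
as needed.

\begin{lemma}\label{lem:observe}
For $u\in H_b$ we have $\|u\|\lesssim\|(1-\Pi)Pu\|+|\ell(u)|$.
\end{lemma}
\begin{proof}
Write $Pu=v+\sum s_j(c_j)$, where $v=(1-\Pi)Pu$, $j$ runs over the end
stations, and $c_j\in L_j$. At a step on a tower define the amplitude
$A\in E_T$ by $\omega(A,a)=\ip u{s(a)}$.

Testing the equation with a beam between two steps shows that $A$ is constant
along the tower, between its end stations, up to $\lesssim\|v\|$. Now test
with a beam which begins or ends at an end station $j$, with $a\in L_j$. By
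\eqref{eq:flux} and $\Pi u=0$ we get $\dist(A,L_j)\lesssim\|v\|$. By
Lemma~\ref{lem:phase}(i), $|A|\lesssim\|v\|$ on open towers. Subtracting a sum
$f\in\cF$ of closed beams achieves the same on closed towers.

For each piece let $E^0=E(\text{its $r_2$-neighbourhood})$, and consider the
amplitudes $A^\pm\in E^0$ of $u-f$ at the times $\pm3r_3$. By
Lemma~\ref{lem:count}, the arriving beams fill $E^0$ up to few dimensions, and
so do the departing ones. Put the remaining components of $A^\pm$ into $\ell$.
Then $|A^\pm|\lesssim\|v\|+|\ell(u)|$.

Testing with beams from time $-3r_3$ to $3r_3$, microlocalised near the ends of
the towers, gives the same bound for the sum of the $c_j$ at this piece. By
Lemma~\ref{lem:phase}(ii) it holds for all $c_j$, and so for $Pu$. Finally,
any test source can be transported to the form $Pz+\sum s(a)$, with steps at
time $3r_3$ and $a\in E^0$. This bounds $\|u-f\|$, and $u\perp\cF$.
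\end{proof}

Let $\Psi=\psi(P/r_2)$, where $0\le\psi\le1$ is smooth, equal to $1$ on
$(-\infty,1]$ and to $0$ on $[2,\infty)$. This operator is local by finite
propagation speed, and it is the identity on all mirrors.

\begin{lemma}\label{lem:blocks}
There are closed local spaces $\cK_\alpha\subset\ker\Pi$ which, together with
their translates, are mutually $P$-orthogonal, and such that $(1-\Pi)\Psi$ is
a sum of tame local maps into the $\cK_\alpha$ and of few tame local operators
of rank one.
\end{lemma}
\begin{proof}
There are three kinds of spaces. For a cell $D$ take the functions in
$H_0^1(D)$ orthogonal to all mirrors. For a tower take the piecewise beams
whose coefficient jumps only at the stations $j$, by elements of $L_j$, and is
zero beyond the end stations.

For a face $F$ put $N_F=(2\pi h)^{1-d}\vol(B^*F)$, where $B^*F$ is its unit
co-ball bundle. By Lemma~\ref{lem:count}, the traces on $F$ of functions
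microlocalised in $\{P\le3r_2\}$ lie in a space $X_F$ whose dimension exceeds
$N_F$ by few. By Lemma~\ref{lem:phase}(iii) and the flux count, the traces of
the standing waves on either side fill $X_F$ up to few dimensions. So does the
intersection $X_F'$ of these two subspaces. The space for $F$ consists of the
pairs of standing waves with a common trace in $X_F'$.

Applied to a tower function, $P$ gives a sum of mirror sources. Applied to a
face function, it gives mirror sources and a density on that face. Cell and
face functions are orthogonal to all mirrors, and face functions vanish on the
other faces. Different towers are microlocally disjoint. This proves the
$P$-orthogonality.

By a partition of unity it suffices to decompose $u=(1-\Pi)\Psi u'$ for $u'$
supported in a fixed compact set. Between consecutive stations $j,j+1$ of a
tower choose the coefficient $\alpha$ such that
\[
 \omega(\alpha,a)=\ip u{s_i(a)}\qquad(a\in L_i,\ i=j,j+1).
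\]
This is possible, tamely, by Lemma~\ref{lem:phase}(i). The jumps lie in the
$L_j$ because these are Lagrangian. By \eqref{eq:flux}, subtracting the
resulting tower functions makes $u$ orthogonal to all mirrors. Next subtract
face functions to remove the components of the traces in the spaces $X_F'$.

After few linear conditions on $u'$, the remainder has negligible traces on
all faces. It has tame derivatives on each cell. Cutting it off in layers of
width $h^N$, with $N$ arbitrarily large, shows that it is a sum of cell
functions. The few excluded directions give the operators of rank one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:border}]
For $u\in H_b$ put $v=(1-\Pi)Pu$ and
\[
 D(u)^2=\sum_\alpha\|Pu|_{\cK_\alpha}\|^2+|\ell(u)|^2.
\]
Lemma~\ref{lem:blocks} gives $\|\Psi v\|\lesssim D(u)$ after enlarging $\ell$.
Moreover
\[
 \ip{Pu}u=\ip{\Psi v}u+\ip{(1-\Psi)Pu}u,\qquad
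 \|(1-\Psi)v\|^2\lesssim\ip{(1-\Psi)Pu}u .
\]
Together with Lemma~\ref{lem:observe} this yields
\begin{equation}\label{eq:positive}
 h^C\|u\|^2\le\ip{Pu}u+h^{-C}D(u)^2,\qquad u\in H_b.
\end{equation}

Let $J$ be the $L^2$-projection onto $H_b$. It does not change $P$-pairings of
elements of the $\cK_\alpha$. Split
$\cK_\alpha=\cK_\alpha^0\oplus\cK_\alpha^1$ spectrally for the form $P$, where
$\cK^0_\alpha$ corresponds to $(-h^{C'},h^{C'})$ and $C'\gg C$. If
$k\in\cK_\alpha^0$ satisfies the few conditions $\ell(Jk)=0$, then
\eqref{eq:positive} gives $\|Jk\|\le h^{C'/3}\|k\|$. The contribution of these
$k$ to $D(u)$ is absorbed by the left side of \eqref{eq:positive}. Put the
remaining few functionals $\ip{Pu}k$, $k\in\cK^0_\alpha$, into $\ell$.

On the sum of the $J\cK_\alpha^1$ the form $P$ is block diagonal and tamely
invertible. So the projection $Q$ onto its $P$-orthogonal complement in $H_b$
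is tame and local. By \eqref{eq:positive}, for a tame $t$ the form
\[
 \ip{Pu}u+t|\ell(Qu)|^2
\]
is bounded below by $\frac12h^C\|u\|^2$ on this complement. Hence it is tamely
invertible on $H_b$. Take the end mirrors as sources of the first kind. Take
the components of $\ell QJ$ as sources of the second kind, with $S=-1/t$. All
these sources annihilate $\cF$, and the count follows from
Lemmas~\ref{lem:count} and~\ref{lem:section}.
\end{proof}

\section{Assigning resonators to the variables}\label{sec:wire}

\begin{proposition}\label{prop:wire}
For small $\eps_0$ there are a regular bordered form \eqref{eq:border}, an
orthonormal system $(f_i)$ in $\cF$ indexed by its variables, and a fixed
compact set $\cO'\subset\cO$, such that:
\begin{enumerate}
\item[(i)] $f_i$ is microlocalised within $O(r_1)$ of a circle
$\gamma_i\in\cU$, and $V^{1/2}f_i$ is exponentially small;
\item[(ii)] either $b_i=0$, or $b_i$ is microlocalised within $O(r_1)$ of a
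pair $(x_i,\pm\xi_i)$ of some port, and $\gamma_i$ is a circle of that port
passing within $O(r_1)$ of $x_i$;
\item[(iii)] $S_{ij}=0$ unless $\gamma_i$ and $\gamma_j$ pass within $O(r_1)$
of a common point of $\widetilde M$ over $\cO'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Two operations preserve regularity. One is the substitution
$u\mapsto u-\sum c_iz_i$ with tame local $z_i$, which transports the sources.
The other adds variables whose own block has a tame local inverse and whose
elimination returns the old form.

\emph{Sources.} Let $b$ be a source of the second kind. Take its microlocal
part $b_1$ in a slightly smaller version of $\cZ$, and view it on the sphere.
Integrating the periodic wave group transports $b_1$ to its component of
degree $l$. Since $b\perp\cF$, this component is negligible near
$\overline{\cC_2}$. So $b$ can be transported out of $\cC_2$, and from there to
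the ports. After these substitutions $S$ has few independent rows.

Split each new source into $O(r_1^{-2d})$ parts $b^\nu$, microlocalised as in
(ii). Replace $2c\ip bu$ by
\[
 2\sum_\nu\bigl(c^\nu\ip{b^\nu}u+\mu^\nu(c^\nu-c)\bigr).
\]
Since $h^{1/200}=r_1^{6d}$, both the rank of $S$ and the number of variables
not of the first kind are now $O(r_1^{4d}h^{1-d})$.

\emph{Boxes.} In a large compact part of $\cU\setminus\cC_0$ take balls of
radius $r_1$ about a maximal $4r_1$-separated set of unoriented circles. We
call them \emph{boxes}. By Lemma~\ref{lem:count} each carries at least
$c\,r_1^{2d-2}h^{1-d}$ orthonormal resonators, and different boxes are
orthogonal.

Divide the port hypersurfaces into patches of size $r_1$. At least
$cr_1^{1-d}$ boxes of the port pass near each patch, and each box passes near
$O(1)$ patches. Distribute the sources of the first kind in a patch evenly
among its boxes. Each box receives $O(\eps_0r_1^{2d-2}h^{1-d})$ variables,
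with a constant depending only on the ports. Fix $\eps_0$ so that this is at
most half its capacity. All other variables together occupy a fraction
$O(r_1^2)$ of one box, and we assign them according to (ii).

\emph{Connections.} Call two lifted circles of $\cU\setminus\cC_0$ related if
they lie in one component or meet over $\cO$. The circles near a given ruling
are related, because $\cC_0$ has codimension at least $2$. If two rulings meet
at $x$, the circles near either of them sweep out a neighbourhood of $x$, so
some of them meet over $\cO$. By (G2), any two circles are therefore joined by
a chain of related ones.

By compactness we can choose $\cO'$, and the region covered by boxes, so that
any fixed bounded collection of lifted boxes in use is visited by a walk of
length $p=O(r_1^{-2d})$ whose consecutive boxes meet as in (iii). Write $S$ as
a sum of $O(r_1^{4d}h^{1-d})$ terms $\pm(x_1+\dots+x_p)^2$, where $x_i$ is a
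linear form in the variables of the $i$-th box of such a walk. Replace each
term by
\[
 2\sum_{i=1}^p\mu_i(y_i-y_{i-1}-x_i)\pm y_p^2,\qquad y_0=0,
\]
and assign $y_i,\mu_i$ to the $i$-th box. This gives (iii). The
$O(r_1^{2d}h^{1-d})$ new variables fit into the boxes.
\end{proof}

For any point $x$ near $\gamma_i$ we can transport $f_i$ to a source $\phi_i^x$
microlocalised within $O(r_1)$ of the covectors of $\gamma_i$ at $x$. Then
$\ip{\phi_i^x}f=\ip{f_i}f$ on $\cF$. Define
\begin{align*}
 K_1(u,v)&=\sum_i\bigl(\ip{b_i}u\ip{\phi_i^{x_i}}v
 +\ip{\phi_i^{x_i}}u\ip{b_i}v\bigr),\\
 K_2(u,v)&=\sum_{i,j}(S_{ij}-\delta_{ij})
 \ip{\phi_i^{x_{ij}}}u\ip{\phi_j^{x_{ij}}}v,
\end{align*}
where $x_{ij}=x_{ji}$ is a common point as in (iii). Both forms are tame and
have range $O(r_1)$.

\section{Realisation by small potentials}\label{sec:pot}

\subsection{One scatterer}

Let $\nu$ be a large integer. Consider $\Delta-\mu$ on the unit ball of a space
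of constant curvature, where $\mu$ and the curvature lie in $[0,\nu^{-10}]$.
Let
\[
 G=t^{2-d}G_1(t)+G_2(t)\log t,\qquad t=\dist(x,y),
\]
be a fundamental solution, with $G_1,G_2$ holomorphic and bounded by $\nu$ on
$|t|\le3$. The regular solutions are spanned by the multipoles $J_j(t)Y$, where
$Y$ is a normalised harmonic of degree $j$ on $\Sp^{d-1}$ and $J_j\sim t^j$.
For $j=O(\nu)$, the function $J_j/t^j$ is holomorphic and close to $1$ on
$|t|\le2$. Let $\mathcal M_\nu$ be the span of the multipoles with $j\le\nu$,
and declare them orthonormal. For a small potential put
\[
 T_W(u,v)=\ip{W(1+GW)^{-1}u}v,\qquad Q_W(u,v)=\ip{WGWu}v .
\]

\begin{lemma}\label{lem:scatter}
Given $m$, there is $C_m$ such that, for large $\nu$, every symmetric form on
$\mathcal M_\nu$ of norm at most $\nu^{-C_m\nu}$ is the restriction of some
$T_W$, with $W$ real, smooth, compactly supported and
$\|W\|_{C^m}\le\nu^{-\nu}$.
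\end{lemma}

\begin{proof}
Let $\beta$ be a large integer. Constants in exponents will not depend on it.
For $t_0\in[\frac1{20},\frac1{10}]$ let $\mathcal W(t_0)$ consist of the $W$
with $\|W\|_{C^m}\le1$ which are supported in a ball of radius $\nu^{-\beta}$
centred on $\{t=t_0\}$, and are orthogonal to the polynomials of degree
$\le\beta\nu$ in the normal coordinates of that ball. By Taylor's formula,
such a $W$ pairs to $O(\nu^{-\beta^2\nu/2})$ with any function of size
$\nu^{O(\nu)}$ that is analytic on a scale $\nu^{-O(1)}$.

\emph{Step 1. Modulo rotation-invariant forms, the convex hull of
$\{Q_W:W\in\mathcal W(t_0)\}$ contains a ball about $0$ of radius
$\nu^{-O(\beta\nu)}$.}

Let $(c_{pq})$ be a symmetric unit matrix annihilating the invariant forms.
Put $H(x,y)=\sum c_{pq}u_p(x)u_q(y)$, where the $u_p$ are the multipoles. Then
\[
 \ip c{Q_W}=\iint W(x)G(x,y)H(x,y)W(y).
\]
For some $y_0\in\{t=t_0\}$ the solution $H(\cdot,y_0)$ has size at least
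$C^{-\nu}$ on the ball of radius $1/8$ about the origin. Expand it about $y_0$.
Comparing the radii $1/4$ and $1/2$, we find a multipole $J_jY$ with
$j=O(\nu)$ whose coefficient is at least $C^{-\nu}$.

In polar coordinates about $y_0$, apply the transpose of
\[
 \prod_{i=1}^{\beta\nu+d}(t\partial_t-j-2+d-i)^2
\]
to a positive Gevrey bump on $[\nu^{-2\beta},2\nu^{-2\beta}]$. If $d=2$,
include one more factor $t\partial_t-j$. Multiply by $Y$, divide by the volume
density, and call the result $W_2$. It has the required vanishing moments. It
also annihilates all terms of the expansion of $GJ_jY$ up to relative order
$\beta\nu$, except the leading one. After normalisation,
\[
 \|W_2\|_{C^m}\le\nu^{O(\beta\nu)},\qquad
 \int W_2(x)G(x,y_0)H(x,y_0)\,dx=1.
\]

Let $W_1$ be a bump of mass one and radius $\nu^{-C\beta\nu}$ at $y_0$, minus a
function with the same moments up to order $\beta\nu$, supported at distance
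between $\nu^{-\beta}/2$ and $\nu^{-\beta}$ from $y_0$. Its norm is
$\nu^{O(\beta\nu)}$. The moments of $W_2$ make its interaction with the second
part at most $\nu^{-\beta^2\nu+O(\beta\nu)}$. So the mixed term of $W_1$ and
$W_2$ is $1+o(1)$. A multiple $W\in\mathcal W(t_0)$ of one of $W_1\pm W_2$ thus
satisfies $|\ip c{Q_W}|\ge\nu^{-O(\beta\nu)}$.

Under rotations of $W$, this quantity is a polynomial of degree $\le2\nu$ on
$SO(d)$ with mean zero. By Bernstein's inequality its maximum is at least
$\nu^{-C}$ times its supremum norm. Separation of convex sets proves the claim.

\emph{Step 2. Every invariant form equals $\int Wuv$ for a radial $W$,
supported near the origin, which depends linearly on the form with norm
$\nu^{O(\nu)}$.}

We must prescribe $\int WJ_j^2$ for $j\le\nu$. Since
$J_j^2=t^{2j}(1+O(t^2))$, this is a triangular system for the even moments of
$W$. Prescribe them up to order $4\nu$, with zeros above order $2\nu$, by a
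function supported in $\{t\le\nu^{-C}\}$. The higher moments are then a small
perturbation.

\emph{Step 3.} B\'ar\'any's theorem \cite{Ba} says that a point lying in the
convex hull of each of $D+1$ subsets of $\R^D$ lies in the convex hull of a
choice of one point from each. Apply it to plus and minus each vector of an
orthonormal basis modulo invariant forms, scaled by $\nu^{-O(\beta\nu)}$. Use
a different radius $t_0$ for every set, the radii being $\nu^{-O(1)}$-separated.

Weight the chosen potentials by square roots of the coefficients, and add a
radial term from Step 2. This gives a continuous map $T\mapsto W(T)$ with
$\|W(T)\|_{C^m}\le\nu^{O(\beta\nu)}|T|^{1/2}$. In the Born series, the terms
$-Q_W$ of the individual potentials and the linear term of the radial one add
up to $T$. The other linear terms and the mixed quadratic terms are small by
the vanishing moments. Therefore
\[
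 |T_{W(T)}-T|\le\nu^{O(\beta\nu)}\bigl(|T|^{3/2}+\nu^{-\beta^2\nu/2}\bigr).
\]
Take $1\ll C'\ll\beta$. On the ball $|T|\le\nu^{-C'\beta\nu}$ the error is at
most half the radius. By Brouwer's theorem the image contains the ball of half
that radius.
\end{proof}

\subsection{Many scatterers}

\begin{proposition}\label{prop:real}
Given $m$, there are a negligible number $\eta>0$ with
$\log(1/\eta)=o(1/h)$, a smooth real $W$ on $M$ with negligible $C^m$-norm, and
a local linear map $f\mapsto\hat f$ on $\cF$, with the following properties.
The difference $\hat f-f$ is negligible. Both it and $W$ are supported over a
fixed compact subset of $\cO$. For unit vectors $f,f'\in\cF$,
\begin{align}
 (P+W)\hat f&=\eta K_1f+O(\eta h^\infty),\label{eq:real1}\\
 \ip{(P+W)\hat f}{\hat f'}&=\eta T(f,f')+\eta^2K_2(f,f')
 +O(\eta^2h^\infty).\label{eq:real2}
\end{align}
Here $T-K_1$ is negligible on $\cF$, and $T(f^\inn,f'^\inn)$ is exponentially
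small.
\end{proposition}

\begin{proof}
Put $n=\lceil h^{-1+\delta/2}\rceil$ and $\Lambda=h^{-n}$. Exponentially small
terms are smaller than all powers of $\Lambda^{-1}$. The cut-off defining $\cF$
is Gevrey, so this persists after $O(n)$ differentiations. We may therefore
treat $f$ as an exact solution over compact parts of $\cO$. By Cauchy's
estimates its Taylor polynomial of degree $pn$ approximates it within distance
$O(r_1)$, in the $C^n$-norm, up to $\Lambda^{C-p\delta/3}$. For $p=1$ the
error in any fixed $C^k$-norm is negligible.

\emph{Step 1: the form $T$.} In each port write the kernel
$\sum b_i(y)\phi_i^{x_i}(y+t)$, including volume densities, as $k(y,t)$. After
a negligible change of the $b_i$ and $\phi_i^{x_i}$, its Fourier transform in
$y$ is supported close to the vectors $(\pm\xi\pm e)/h$. Let $\chi$ be the
convolution of a Gaussian of variance $h$ with the indicator of a ball in $O$
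containing the sources well inside. Truncate it by a Gevrey cut-off where it
is exponentially small. Put
\[
 D(u,v)(y)=\chi(y)\int_{|t|\le Cr_1}k(y,t)
 \bigl(u(y)v(y+t)+v(y)u(y+t)\bigr)\,dt.
\]
Then $\int D\,dy$, summed over the ports, is $K_1$ up to a negligible error.

As \emph{centres} $x_a$ take a grid of mesh $h^2$ in each port, together with
an $r_1$-dense subset of $\cO'$. Shift the grids so that all centres are
$10h^5$ apart. At a grid point let $T^1_a(u,v)$ be $h^{2d}D(u,v)(x_a)$, with
$u$ and $v$ replaced by their Taylor polynomials of degree $n$. At the other
centres let $T_a^1=0$. Put $T=\sum T_a^1$. By Poisson summation, $T-K_1$ is
negligible on $\cF$.

For $Y_c,Y_{c'}$ with $c,c'\in\cC_1$, the Riemann sum differs from the
corresponding integral by an exponentially small amount. By Cauchy's formula
this integral is a superposition, of total weight $\Lambda^C$, of integrals
\[
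 \int e^{iq\cdot y/h-|y-y'|^2/2h}\,Y_c(y)Y_{c'}(y+\zeta)\,dy,
 \qquad |\zeta|=O(h),
\]
with $q$ close to $\pm\xi\pm e$. The integrand is exponentially small except
near $y'$ and near both circles. There the phase has gradient close to
$q+e'+e''$, which is bounded below by \eqref{eq:protect}. A small imaginary
shift of the contour makes the integral exponentially small. This proves the
assertions about $T$.

\emph{Step 2: point scatterers.} Let $G$ be the radial fundamental solution of
$P$ on the sphere which vanishes at distance $h/10$. Let $\pi$ be a smooth map
with tame derivatives which collapses each ball $B(x_a,2h^5)$ to its centre and
moves points by $O(h^5)$. Put
$\theta_y(x)=\theta(\dist(\pi(x),y)/C_1r_1)$, where $C_1$ is large and $\theta$
is a cut-off equal to $1$ on $[0,1]$. The functions $\theta_a=\theta_{x_a}$ are
constant near each centre.

Let $T_a=\eta T_a^1+\eta^2T_a^2$. Here $T_a^2$ is a symmetric form in the jets
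of order $pn$ at $x_a$, with coefficients bounded by a power of $\Lambda$. We
choose $p$ and $T^2_a$ below, and afterwards $\eta$ as a high power of
$\Lambda^{-1}$. Solve
\[
 E_a(x)=T_a\bigl(F_a,G(x,\cdot)\bigr),\qquad
 F_a=f-\sum_{b\ne a}\theta_bE_b
\]
up to $O(\eta^5)$ by finitely many iterations. Each $F_a$ solves $PF_a=0$ in
$B(x_a,2h^5)$. Outside the balls $B(x_a,h^5)$ put
$\tilde f=f-\sum\theta_aE_a$. In Step 3 we find $W$, and continue $\tilde f$
into the balls, so that
\begin{equation}\label{eq:source}
 (P+W)\tilde f=-\sum_a[P,\theta_a]E_a+O(\eta^4).
\end{equation}
The sum on the right vanishes in the balls $B(x_a,2h^5)$.

Define the tame function
\[
 z_f(x)=\int\theta_y(x)\,D\bigl(f,G(x,\cdot)\bigr)(y)\,dy,
\]
summed over the ports. Then $Pz_f$ is $K_1f$ plus the same integral with
$[P,\theta_y]$ in place of $\theta_y$, up to a negligible error. In the latter
integral $x$ and $y$ are about $C_1r_1$ apart. So Taylor truncation and passage
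to the Riemann sum change it negligibly, and it equals minus the coefficient of
$\eta$ in \eqref{eq:source}. Hence $\hat f=\tilde f+\eta z_f$ satisfies
\eqref{eq:real1}.

By Green's formula, the pairing of \eqref{eq:source} with $f'$ is
$\sum T_a(F_a,f')+O(\eta^3)$. Expanding in $\eta$ gives
\[
 \ip{(P+W)\hat f}{\hat f'}=\eta T(f,f')
 +\eta^2\sum_a(T_a^2+Q_a)(f,f')+O(\eta^2h^\infty).
\]
The $Q_a$ collect the products of two first-order terms, and we symmetrise
them. They do not depend on $p$, $T^2$, $\eta$ or $W$. Every factor has range
$O(r_1)$ and involves at most $n$ derivatives of $f$ or $f'$. So $Q_a$ is
bounded by $\Lambda^C$ times the $C^n$-norms of $f,f'$ on $B(x_a,Cr_1)$. Split
$K_2=\sum K_{2,a}$ in the same manner. Define $T_a^2$ as $K_{2,a}-Q_a$,
evaluated on the Taylor polynomials of degree $pn$ at $x_a$. For a large fixed
$p$ this gives \eqref{eq:real2}.

\emph{Step 3: the potential.} Put $\nu=20pn$, $s=h^{C_2}$ and $\eta=s^{3pn}$,
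with $C_2$ large. Rescale $B(x_a,s)$ to the unit ball. The form $T_a$ vanishes
on multipoles of degree above $pn$. On $\mathcal M_\nu$ its norm is at most
\[
 \eta\,\Lambda^Cs^{-2pn}\le\nu^{-C_m\nu},
\]
because $C$ does not depend on $C_2$. Lemma~\ref{lem:scatter} gives a potential
$W_a$ in $B(x_a,s)$ with $T_{W_a}=T_a$ on $\mathcal M_\nu$. Its $C^m$-norm is
still negligible after undoing the rescaling. Put $W=\sum W_a$.

The function $F_a-GW_a(1+GW_a)^{-1}F_a$ is annihilated by $P+W$ in
$B(x_a,h^5)$. At distance $\ge h^5/2$ from $x_a$ it differs from $F_a-E_a$ only
through multipoles of degree above $\nu$. Their contribution is at most
$\Lambda^C(s/h^5)^\nu\le\eta^6$. Gluing the two functions there proves
\eqref{eq:source}. Finally, $\hat f-f$ is negligible because $W$ and
$\eta\Lambda^C$ are.
\end{proof}

\section{Existence of infinitely many gaps}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
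Let $\cA$ be the form of Proposition~\ref{prop:wire}, and apply
Proposition~\ref{prop:real} with $m+d$ in place of $m$. Let $\tau=h^N$, with
$N$ large in terms of the tame bound for the inverse of $\cA$. We claim that
\[
 q=P+\eta^2+W+\tau V
\]
is invertible, uniformly in $\rho$.

Write $u=u_0+\hat f$ with $u_0\perp\cF$ and $f\in\cF$. Put
$c_i=\eta\ip f{f_i}$, and let $f_\perp$ be the component of $f$ orthogonal to
all $f_i$. We measure errors in the norm whose square is
\[
 \|u_0\|^2+|c|^2+\mathcal N(f_\perp),\qquad
 \mathcal N(f)=\eta^2\|f\|_{L^2}^2+\tau\ip{Vf}f.
\]
In this norm $\eta f$ is tame, and so is $f^\out$ by Lemma~\ref{lem:inout}. By
Proposition~\ref{prop:wire}(i), we may replace $f$ by $f_\perp$ in $V^{1/2}f$
and in $f^\out$.

Now $T(f^\inn,f^\inn)$ is exponentially small, and the $b_i$ are microlocally
disjoint from $\cC_1$. Up to negligible errors we therefore have
\[
 \eta T(f,f)=2\sum c_i\ip{b_i}{f^\out},\qquad
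 \eta K_1(f,u_0)=\sum c_i\ip{b_i}{u_0}.
\]
Also $\eta^2(K_2(f,f)+\|f\|_{L^2}^2)=S(c,c)+\eta^2\|f_\perp\|_{L^2}^2$. So
\eqref{eq:real1} and \eqref{eq:real2} give, again up to negligible errors,
\[
 \ip{qu}u=\cA(u_0+f_\perp^\out,c)+\mathcal N(f_\perp)
 +2\tau\ip{Vf_\perp}{u_0}+\tau\ip{Vu_0}{u_0}.
\]
By regularity the first term is $\cA(u_0,\tilde c)$, where
$\tilde c=c-Lf_\perp^\out$. This change of variables is tame in both
directions. In the variables $(u_0,\tilde c,f_\perp)$, the form is the direct
sum of $\cA$ and the identity, up to $O(\tau^{1/2})$. Hence $q$ is invertible,
with $\|q^{-1}\|\lesssim\eta^{-2}$.

It remains to turn the potential $W'=W+\tau V$ into a metric. Put
$E=1-\eta^2$. If $d=2$, take $g'=(1-W'/E)g$. Then $q$ is the form of
$h^2\Delta_{g'}-E$. If $d\ge3$, solve
\[
 h^2\Delta\psi+E\psi\bigl(\psi^{4/(d-2)}-1\bigr)=-W'\psi
\]
on $M$. The linearisation $h^2\Delta+4E/(d-2)$ at $\psi=1$ is uniformly
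invertible on $H^{m+d}$. So the contraction principle gives a solution with
$\|\psi-1\|_{C^m}=O(\tau)$. For $g'=\psi^{4/(d-2)}g$, multiplication by $\psi$
transforms the form of $h^2\Delta_{g'}-E$ into $q$.

The potential $W'$ vanishes on a fixed neighbourhood of $\Sigma$. By the
maximum principle and elliptic estimates, $\psi-1$ and its derivatives are
exponentially small on a smaller one. We cut $\psi-1$ off there, which
preserves invertibility since $\log(1/\eta)=o(1/h)$. For large $l$ we obtain
$g'\in\cG$, close to $g$, with $\lambda_0<Eh^{-2}\notin\sigma(g')$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Start from $g_*$. Theorem~\ref{thm:step} gives successively metrics
$g_n\in\cG$ and open intervals $J_n\subset(n,\infty)$ whose closures are
compact and miss $\sigma(g_n)$. Take the steps so small that the $g_n$ converge
in $C^\infty$ to a metric $g$ close to $g_*$, and that Lemma~\ref{lem:stable}
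applies to $g_n$, $g$ and $\overline{J_n}$ for each $n$. Then all $J_n$ miss
$\sigma(g)$. Undoing the constant rescaling gives the required metric.

In a small ball of $M$, a cut-off of $\exp(i\sqrt\lambda\dist(\cdot,x_0))$
satisfies $\|(\Delta-\lambda)u\|\le C\sqrt\lambda\|u\|$. On a non-compact
covering it has infinitely many disjoint lifts. So the essential spectrum is
unbounded, and the $J_n$ lie in infinitely many different gaps.
\end{proof}

\section{Conclusions}

Neither the topology of $M$ nor the covering group limits the number of gaps of
a smooth periodic metric, and no degeneration of the fundamental domain is
needed. The gaps obtained here are narrow and widely spaced, and we have no
useful lower bound for their counting function.

All deformations after Section~\ref{sec:geo} are conformal and
$C^\infty$-small. The insertion of the round tube is neither. Our argument
therefore does not decide whether, for $d\ge3$, every conformal class contains
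a metric as in the Main Theorem, or whether such metrics are $C^1$-dense.

\end{document}
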